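# The volume ratio of two convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every convex body $K$ in $\mathbb R^n$ contains an affine image $\widetilde L$ of any other convex body $L$ with $(|K|/|\widetilde L|)^{1/n}\le C\sqrt n$, where $C$ is an absolute constant. This order is best possible. The proof gives a lower bound, also of optimal order, for the volume of the unit ball of the space of operators between two normed spaces.

## §0. Introduction.

Ball [B] obtained his reverse isoperimetric inequality by finding the bodies that are worst filled by an ellipsoid. It is natural to ask how well one convex body can be filled by an arbitrary second one. Put

$$vr(K,L)=\inf\big(|K|/|\widetilde L|\big)^{1/n},$$

the infimum being over affine images $\widetilde L$ of $L$ contained in $K$. The cube and the Euclidean ball show that this can be of order $\sqrt n$. Indeed, every $K$ has a partner $L$ for which it is at least $c\sqrt n$, [G-M-P$_1$].

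Giannopoulos and Hartzoulaki [G-H] proved the upper bound $C\sqrt n\log n$ by applying Chevet's inequality to a random matrix. The optimal mean width estimates of [Bi] and [P-P] reduce the logarithm to its square root (see [G-M-P$_2$]). That factor is really present for a Gaussian matrix, even between $\ell_1^n$ and $\ell_\infty^n$. Here it is removed.

**Theorem 1.** For all convex bodies $K$ and $L$ in $\mathbb R^n$, $\ vr(K,L)\le C\sqrt n$.

For symmetric convex bodies $K\subset\mathbb R^n$ and $L\subset\mathbb R^m$, let $K\otimes L$ be the unit ball of the injective tensor product. It consists of the $n\times m$ matrices $T$ with $TL^\circ\subset K$.

**Theorem 2.** For all symmetric convex bodies $K\subset \mathbb R^n$ and $L\subset\mathbb R^m$,

$$|K\otimes L|^{1/nm}\ge c\,|K|^{1/n}|L|^{1/m}.$$

When either body is a cube there is equality with $c=\frac12$.

The matrices used below are Gaussian matrices conditioned on suitable constraints. The difficulty is that these constraints need not be visible among the facets of $K$. For example, the facet normals might all be averages of many coordinate vectors, while the constraints needed are the coordinates themselves. Proposition 3 finds such hidden directions in an arbitrary body. The theorems are deduced from it in Section 1. Section 2 deals with the situation in which there are no hidden directions, and Section 3 reduces the general case to that one.

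**Notation.** $G$ is a standard Gaussian vector and $\gamma$ is its law. The letters $C,c$ denote absolute constants. A *symmetric set* such as $K$ is closed, convex and symmetric about $0$. Its support function is $h_K$ and its *cost* is $\kappa(K)=-\log\gamma(K)$, computed in the space in which it is given.

For random vectors, $\|Y\|^2=\mathbb E|Y|^2$, and $W(Y,a)$ is the supremum of $\mathbb E\langle Y,a\rangle$ over all couplings. Shannon entropy is denoted by $\mathrm{Ent}$, mutual information by $I$, and entropy relative to $\gamma$ by $D$.

Three standard facts are used throughout.

(i) $\kappa(K\cap K')\le\kappa(K)+\kappa(K')$, [R]. Passing to a central section does not increase the cost.

(ii) Call $\mu$ *strongly log-concave* if $d\mu/d\gamma$ is log-concave. Such a $\mu$ is the image of $\gamma$ under a map $\nabla\varphi$ with $0\le\nabla^2\varphi\le \mathrm{Id}$, [C]. So it has Gaussian concentration, and any $\nu$ can be coupled with it at mean square distance at most twice the entropy of $\nu$ relative to $\mu$. In particular, if $X\sim\mu$ is centred then $\|\mathbb E[X|\mathcal F]\|^2\le2I(X;\mathcal F)$.

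(iii) If $x$ is a Lipschitz map with derivative $x'$ and $\mathbb Ex(G)=0$, then $\mathbb Ef(x(G))\le\mathbb Ef(\frac\pi2x'(G)\widetilde G)$ for every convex $f$. Here $\widetilde G$ is an independent copy of $G$, [P$_1$].

## §1. The deduction of the theorems.

**Proposition 3.** There are absolute constants $\Lambda\ge1$, $\Theta\ge(2\Lambda)^5$, $C_0$ and $q_0$ with the following property. Let $q\ge q_0$ and $n\ge n_0(q)$. Let $K$ be a symmetric set in a space of dimension at most $n$, with $\kappa(K)\le ne^{-3q}$. Let $a$ be a symmetric random vector with at most $n^2$ values.

Then there are a subspace $F$ of codimension at most $ne^{-q/20}$, a symmetric set $K'\subset F$, and a set $\mathcal T\subset F$ of at most $ne^{C_0q}$ vectors of length at most $C_0/\sqrt q$, such that

$$K\supset\sqrt q\,(B_2\cap F),\qquad\kappa(K')\le ne^{-3\Theta q},\qquad\mathbb E\,h_{K'\cap\mathcal T^\circ}(a)\le\Lambda\,\mathbb E\,h_K(a).$$

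Here $\mathcal T^\circ=\{x\in F:|\langle x,t\rangle|\le1\text{ for all }t\in\mathcal T\}$.

The starting position is supplied by Pisier's regular ellipsoids, [P$_2$, Chapter 7]. His covering estimate $N(\sqrt nB_2^n,tK)\le e^{Cn/t}$ and Anderson's inequality give the following.

**Lemma 4.** Every symmetric convex body in $\mathbb R^n$ has a linear image $K$ of volume $1$ with $\kappa(tK)\le1+Cn/t$ for all $t\ge C$. □

In this position, (i) shows that central sections of dimension at least $n/3$ have volume radius at least $c$, where the volume radius of a $k$-dimensional body means $|\cdot|^{1/k}$.

**Lemma 5.** Let $q$ exceed a suitable absolute constant and let $n\ge n_0(q,H)$. Let $K,L\subset\mathbb R^n$ have cost at most $ne^{-3q}$. Let $a\in K^\circ$ and $b\in L^\circ$ be random vectors, each ranging in a symmetric family of at most $ne^H$ points.

Then there are subspaces $F,F'$ of codimension at most $2ne^{-q/20}$ and a symmetric set $M\subset F\otimes F'$ of cost at most $n^2e^{-q/2}$, such that $h_M(a\otimes b)\le C$ with probability at least $1-e^{-7}$. If $q\ge H$, the probability is $1$.

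**Proof.** After multiplication by a random sign, $a$ and $b$ are symmetric. Put $q_j=\Theta^jq$, fix $k\ge1$ with $\Theta^k\ge C_0$, and let $J\ge0$ be least with $q_J\ge H$.

Apply Proposition 3 for $j=0,\dots,J+k$, starting from $K_0=K$ and $a_0=a$. The support function of an intersection is the infimal convolution of the support functions. So, on the subspace produced at stage $j$,

$$a_j=p_j+a_{j+1},\qquad\mathbb E\big[h_{\mathcal T_j^\circ}(p_j)+h_{K_{j+1}}(a_{j+1})\big]\le\Lambda^{j+1},$$

where $p_j$ and $a_{j+1}$ are odd functions of $a_j$. Note that $h_{\mathcal T_j^\circ}$ is the gauge of the absolutely convex hull of $\mathcal T_j$.

Obtain $L_j,\mathcal T_j',b_j,p_j'$ from $L$ and $b$ in the same way. Restrict all sets, and project all vectors, to the final subspaces $F$ and $F'$. Then

$$a\otimes b=a_J\otimes b_J+\sum_{j<J}\Big[p_j\otimes b_{j+k}+a_{j+k}\otimes p'_j+\sum_{0\le i<k}p_j\otimes p'_{j+i}+\sum_{0<i<k}p_{j+i}\otimes p'_j\Big].$$

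Let $M$ consist of the matrices $T\in F\otimes F'$ satisfying these conditions.

* For $j<J$, $t\in\mathcal T_j$ and $t'\in\mathcal T_j'$: $\ T^*t\in C_0q_j^{-1/2}L_{j+k}$ and $Tt'\in C_0q_j^{-1/2}K_{j+k}$.
* For $t\in\mathcal T_i$ and $t'\in\mathcal T'_{i'}$ with $j=\min(i,i')<J$ and $|i-i'|<k$: $\ |\langle T,t\otimes t'\rangle|\le Cq_j^{-1/2}$.
* For all values $x$ of $a_J$ and $y$ of $b_J$: $\ |\langle T,x\otimes y\rangle|\le C\sqrt{q_J}\,|x||y|$.

Each condition of the first kind costs at most $ne^{-3q_{j+k}}$. The others are slabs, whose half-widths are large multiples of $\sqrt{q_j}$, respectively $\sqrt{q_J}$. By (i), the total cost is at most $Cn^2\sum_je^{-q_j}$.

By Markov's inequality, outside an event of probability $e^{-7}$ all the gauges at stage $j$ are at most $C(2\Lambda)^j$. Also $|a_J|\le h_{K_J}(a_J)/\sqrt{q_J}$, and similarly for $b_J$. So, outside this event,

$$h_M(a\otimes b)\le C\sum_{j\le J}(2\Lambda)^{2j}q_j^{-1/2}\le C.$$

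If $q\ge H$ then $J=0$ and no event has to be excluded. □

**Proof of Theorem 2.** Tensoring two Cartesian powers gives a Cartesian power of $K\otimes L$. So it may be assumed that $m=n$ and, by approximation, that the bodies are polytopes.

For $H\ge1$, let $\lambda(H)$ be the supremum of $|K\otimes L|^{-1/n^2}$ over all $n$ and all symmetric polytopes of volume $1$ with at most $ne^H$ facets. In John's position the bodies contain $B_2^n$ and have volume at most $2^n$, [B]. So (i), applied to $n^2e^{2H}$ slabs, gives $\lambda(H)\le C\sqrt H$. It therefore suffices to prove

$$\lambda(H)\le C\,\lambda(H+1)^{3/4}.\tag{1}$$

Taking powers again, assume that $n$ is even and very large in terms of $H$. Put $K$ and $L$ in the position of Lemma 4. Choose a facet of $K\otimes L$ at random according to the cone-volume measure. Its normal is $a\otimes b$, with $a$ and $b$ vertices of $K^\circ$ and $L^\circ$. Minkowski's first inequality says that every convex body $M$ satisfies

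$$|M|^{1/n^2}\le|K\otimes L|^{1/n^2}\,\mathbb E\,h_M(a\otimes b).$$

Fix a large absolute constant $q$. For $i=0,1,\dots,\lceil H\rceil$, apply Lemma 5 with parameter $q+i$ to $t_iK$ and $t_iL$, where $t_i=Ce^{3(q+i)}$. Use the law of $(a,b)/t_i$ conditioned on failure at all earlier steps.

Intersecting the results gives subspaces $F,F'$, which can be cut down to dimension $n/2$, and a set $M'\subset F\otimes F'$ with

$$|M'|\ge\gamma(M')\ge e^{-n^2},\qquad\mathbb E\,h_{M'}(a\otimes b)\le C\sum_ie^{-7i}t_i^2\le C.$$

The splittings $F\oplus F^\perp$ and $F'\oplus F'^\perp$ determine three further blocks of matrices. The section of $K\otimes L$ by each block is a tensor product of sections of $K$ and $L$, so its volume radius is at least $c/\lambda(H+1)$. Let $M$ be the sum of $M'$ and these three sections. Then $\mathbb E h_M(a\otimes b)\le C+3$ and $|M|^{1/n^2}\ge c\,\lambda(H+1)^{-3/4}$. This proves (1). □

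**Proof of Theorem 1.** Let $v_n$ be the infimum, over symmetric $K,L\subset\mathbb R^n$ of volume $1$, of

$$n^{-1/2}\max\{|\det T|^{1/n}:T\in K\otimes L\}.$$

Let $n\ge2$ and $m=\lfloor n/2\rfloor$. Use the position of Lemma 4 and put $Q=[-1,1]^n$. By (i), $K\cap Q$ and $L\cap Q$ have volume radius at least $c$. By Theorem 2, so does their tensor product. This product lies in a cube, so $\gamma(K\otimes L)\ge e^{-Cn^2}$.

The $m$-th smallest singular value of a Gaussian matrix is below $\alpha\sqrt n$ with probability at most $(C\alpha)^{m^2}$, [Sz]. Hence some $T\in K\otimes L$ has $n-m$ singular values exceeding $c\sqrt n$.

Between the spans of the remaining singular vectors there is a matrix $T'\in K\otimes L$ whose $m\times m$ determinant is at least $(cv_m\sqrt m)^m$ in modulus. The polynomial $t\mapsto\det(T+tT')$ has degree $m$. Somewhere on $[-1,1]$ its modulus is at least $2^{-m}$ times that of its leading coefficient. Thus $v_n^n\ge c^nv_m^m$, and $\inf v_n>0$ by induction.

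Now let $K,L$ be any symmetric bodies and apply this to $K$ and $L^\circ$. There is a $T$ with $TL\subset K$ and

$$|TL|^{1/n}\ge c\sqrt n\,|K|^{1/n}\big(|L||L^\circ|\big)^{1/n}\ge c\,|K|^{1/n}/\sqrt n,$$

by the reverse Santaló inequality [B-M].

For general bodies, put the centroid of $K$ at $0$ and use $K\cap(-K)$ and $L-L$. These satisfy $|K\cap(-K)|\ge2^{-n}|K|$, [M-P], and $|L-L|\le4^n|L|$, by the Rogers–Shephard inequality. □

## §2. Random vectors with small marginals.

In this section $R\ge10$ and $B\ge1$ are fixed, $q$ is large in terms of them, and the dimension is at most $n$. Put

$$\tau=e^{-q},\qquad\varepsilon=\tau^{R-1/4},\qquad\beta=\sqrt{Rq}.$$

Let $s$ satisfy $n\tau^{R+1/4}\le s\le n\tau^{R-1/4}$. Let $\mathcal L$ be the convex set of random vectors $y$ such that

$$\mathbb E\cosh\langle y,v\rangle\le1+\varepsilon\quad\text{whenever }|v|\le1.$$

**Proposition 6.** Let $\|G-X\|^2\le2n\tau^3$. Let $u$ be a symmetric random vector with finitely many values and $\mathrm{Ent}(u)\le s$. Let $S$ be a conditional expectation of a standard Gaussian vector, with $e^B\beta S\in\mathcal L$. Then, for every joint law of $S$ and $u$,

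$$\mathbb E\langle S,u\rangle\le CR^{1/20}\Big(W(X,u)+\sqrt{s/B}\,\|u\|\Big).$$

Such a bound with $\sqrt R$ in place of $R^{1/20}$ would be useless in Section 1. The gain comes from the next lemma, which is familiar from the theory of the joint spectral radius, [Pr].

**Lemma 7.** If $\Sigma$ is a bounded random symmetric matrix with $\Sigma\ge0$, then $\|\mathbb E\,\Sigma^{\otimes k}\|_{op}\le\sup_{|v|=1}\mathbb E|\Sigma v|^k$.

**Proof.** Call the supremum $\mu$. For independent copies $\Sigma_j$,

$$\|\mathbb E\Sigma^{\otimes k}\|_{op}^m\le\mathbb E\big(\operatorname{tr}\Sigma_1\cdots\Sigma_m\big)^k\le n^{k-1}\sum_i\mathbb E|\Sigma_1\cdots\Sigma_me_i|^k\le n^k\mu^m.$$

Let $m\to\infty$. □

In the next two lemmas, $\theta$ is a symmetric random vector with finitely many values and law $\pi$, such that

$$\mathrm{Ent}(\theta)\le s,\qquad\|\theta\|^2\le Bs,\qquad\beta\theta\in\mathcal L.$$

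Put $w_\delta(Y)=\inf\{W(Y',\theta):\|Y-Y'\|\le\delta\}$. Then

$$w_{\delta+\delta'}(Y_1+Y_2)\le w_\delta(Y_1)+w_{\delta'}(Y_2),\qquad w_{|t|\delta}(tY)=|t|\,w_\delta(Y).$$

Conditional expectation does not increase $w_\delta$. By Strassen's theorem [St], $w_\delta$ is therefore monotone for the convex order.

**Lemma 8.** Let $Y=G+Z$, where $Z$ is symmetric, square-integrable and independent of $G$. Let $\delta>0$ and $\rho=\delta^2/s$. There is a smooth even function $\Psi$ with $0\le\nabla^2\Psi\le\mathrm{Id}$ such that

a) $W(Y-\nabla\Psi(Y),\theta)+\|\nabla\Psi(Y)\|^2/2\rho\le w_\delta(Y)+2s$;

b) $\mathbb E\,\partial_v^2\Psi(Y+z)\le3\sqrt{\rho\varepsilon}$ whenever $|v|=1$ and $|z|\le\beta-1$.

**Proof.** For a function $\chi$ on the range of $\theta$, put

$$\Psi_0(t)=\rho\log\sum_\theta\pi(\theta)e^{\langle\theta,t\rangle-\chi(\theta)},\qquad\Psi(y)=\min_t\big\{\Psi_0(t)+\tfrac12|y-t|^2\big\}.$$

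The quantity $V=\mathbb E\Psi(Y)/\rho+\mathbb E\chi(\theta)$ is convex in $\chi$ and coercive modulo constants. Choose an even minimiser.

Put $T=Y-\nabla\Psi(Y)$. Given $T$, draw $\theta$ with probabilities proportional to $\pi(\theta)e^{\langle\theta,T\rangle-\chi(\theta)}$. Minimality says that the resulting law of $\theta$ is $\pi$. Also $\nabla\Psi(Y)=\rho\,\mathbb E[\theta|Y]$. So, if $\|Y-Y'\|\le\delta$,

$$V=\mathbb E\langle\theta,Y\rangle-I(\theta;Y)-\|\nabla\Psi(Y)\|^2/2\rho\le W(Y',\theta)+\delta^2/2\rho.$$

On the other hand, $\langle\theta,T\rangle\le\Psi_0(T)/\rho+\chi(\theta)-\log\pi(\theta)$ pointwise. Hence $W(T,\theta)\le V-\|\nabla\Psi(Y)\|^2/2\rho+s$. This proves a).

For $|z|\le\beta$,

$$\Psi(Y+z)-\Psi(Y)\le\Psi_0(T+z)-\Psi_0(T)\le\rho\big(\mathbb E[e^{\langle\theta,z\rangle}|T]-1\big).$$

Therefore the even convex function $\mathbb E\Psi(Y+z)-\mathbb E\Psi(Y)$ lies between $0$ and $\rho\varepsilon$ on this ball. Its second difference at $z$ in the direction $v$ is at most $2\rho\varepsilon$. So $\mathbb E\,\partial_v^2\Psi(Y+z+tv)\le2\rho\varepsilon$ for some $|t|\le1$.

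Since $0\le\partial_v^2\Psi\le1$, the shift $tv$ can be removed from $G$ by the Cauchy–Schwarz inequality. This gives b). □

For $r\ge1$ put $w(r)=s+w_\delta(G)$, where $\delta^2=n\tau^r$. This increases with $r$, and by (ii) it is at most $C\sqrt B\,s$.

**Lemma 9.** $W(G,\theta)\le CR^{1/20}\,w(2)$.

**Proof.** It will be shown that if $m$ is a fixed integer, $r'\ge1$ and $2r'\le r\le\min(2^mr',R+1)$, then

$$w(2r)\le w(r)+Cw(r')+C_mw(1).\tag{2}$$

Use (2) with $r=2^j$ and $r'=2^{mi}$, where $mi<j\le m(i+1)$. This gives $w(2^{j+1})\le C_m'(1+Cm)^{j/m}w(2)$ for $2^j\le R+1$. Fix $m$ so that $(1+Cm)^{1/m}\le2^{1/20}$. The lemma follows, since

$$W(G,\theta)\le w(R+1)+\sqrt{n\tau^{R+1}Bs}\le2w(R+1).$$

*Step 1.* Apply Lemma 8 to $G$ with $\delta^2=n\tau^r$, and call the gradient $x$. It is odd and $1$-Lipschitz, and

$$W(G-x(G),\theta)\le w(r)+s,\qquad\|x(G)\|^2\le C\sqrt B\,n\tau^r.$$

Let $N=\lfloor\tau^{r'-r}\rfloor$ and let $g_1,\dots,g_N$ be further independent standard Gaussian vectors. Put

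$$Y=G+\tfrac1{10}\sum_{i\le N}x(g_i).$$

Apply Lemma 8 to $Y$ with $\delta^2=C\sqrt B\,n\tau^{r'}$, so that $w_\delta(Y)\le w(r')$. Here $\rho\varepsilon\le\tau^{r'/3}$. Put $\tilde x(g_1)=\mathbb E[\nabla\Psi(Y)|g_1]$, an odd function. Since $\mathbb E[Y|g_1]=x(g_1)/10$, part a) gives

$$W\big(\tfrac1{10}x(g_1)-\tilde x(g_1),\theta\big)\le3w(r').\tag{3}$$

*Step 2.* Let $J$ be the derivative of $\tilde x$ at $g_1$, and let $\Sigma=JJ^*\le\mathrm{Id}$. Fix a unit vector $v$ and put $\phi=\partial_v^2\Psi$. By the chain rule,

$$|\Sigma v|^2\le|J^*v|^2\le\mathbb E[\phi(Y)|g_1].$$

Let $\mathcal E$ be the set of $g_1$ for which the right side exceeds $\tau^{r'/7}$. It is claimed that $\gamma(\mathcal E)<\tau^{4r}$.

Suppose not. A set of measure at least $\tau^r$ under $\gamma(\cdot|\mathcal E)$ then has Gaussian measure at least $\tau^{5r}$. By concentration, its $5\sqrt{rq}$-neighbourhood has Gaussian measure at least $1-\tau^r$. By Strassen's coupling theorem [St], there are independent identically distributed pairs $(g_i,g_i')$ such that $g_i'\sim\gamma(\cdot|\mathcal E)$ and $|g_i-g_i'|\le5\sqrt{rq}$ except with probability $\tau^r$.

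Put $z_i=(x(g_i')-x(g_i))/10$ when this bound holds, and $z_i=0$ otherwise. Thus $|z_i|\le\frac12\sqrt{rq}\le\beta-1$. By symmetry between the indices,

$$\mathbb E[\phi(Y)|g_1\in\mathcal E]\le\tau^r+\frac1N\sum_i\mathbb E\,\phi(Y+z_i).$$

The shifts $z_i$ depend on $Y$. They can be replaced by an independent shift, as in Wyner's soft covering argument [W]. Let $\ell_z$ be the density of $G+z$ with respect to $\gamma$. Then

$$\mathbb E\int\Big|\frac1N\sum_i\ell_{z_i}-\mathbb E\ell_{z_1}\Big|^2d\gamma\le\frac{\tau^{-r/4}}N\le2\tau^{r/4}.$$

Condition on all the pairs, integrate in $G$, and use Lemma 8 b). The result is

$$\mathbb E[\phi(Y)|g_1\in\mathcal E]\le\tau^r+2\tau^{r/8}+3\tau^{r'/6}<\tau^{r'/7},$$

a contradiction. Hence, with $k_0=56\cdot2^m$,

$$\mathbb E|\Sigma v|^k\le2\tau^{4r}\qquad(k\ge k_0,\ |v|\le1).\tag{4}$$

*Step 3.* Apply Lemma 8 to $G$ with $\delta^2=n\tau$, and let $\Phi$ be the identity minus the resulting gradient. Then $W(\Phi(G),\theta)\le2w(1)$ and $\|\Phi(G)\|^2\le n$. By b), $A=\mathbb E\Phi'(G)\ge\frac12\mathrm{Id}$.

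Put $\Sigma_1=\frac14A^{-1}\Sigma A^{-1}$. This matrix is at most $\mathrm{Id}$ and also satisfies (4). Let $g,g'$ be new independent standard Gaussian vectors. For $0\le t\le1$ put

$$y_t=\mathbb E\big[\Phi\big(t\Sigma_1^{1/2}g+(\mathrm{Id}-t^2\Sigma_1)^{1/2}g'\big)\,\big|\,\Sigma,g\big].$$

The argument of $\Phi$ is standard Gaussian, so $W(y_t,\theta)\le2w(1)$.

By Mehler's formula, $y_t=\sum_{k\ge1}t^kY_k$, with orthogonal terms and $Y_1=A\Sigma_1^{1/2}g$. If $\Phi_k$ is the $k$-th Hermite component of $\Phi$, then

$$\|Y_k\|^2\le\|\mathbb E\,\Sigma_1^{\otimes k}\|_{op}\,\|\Phi_k\|^2.$$

Choose $c_j$ and $t_j\in(0,1]$, depending only on $m$, so that $\sum_jc_jt_j^k$ is $1$ for $k=1$ and $0$ for $1<k\le k_0$. Lemma 7 and (4) give

$$\Big\|Y_1-\sum_jc_jy_{t_j}\Big\|^2\le C_mn\tau^{4r}.$$

Now $2Y_1$ has the same law as $Jg$. By (iii), $w_\delta(\tilde x(g_1))\le C_mw(1)$ for $\delta^2=C_mn\tau^{4r}$. Together with (3) and the first inequality of Step 1, this proves (2). □

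**Proof of Proposition 6.** By homogeneity assume that $s\|u\|^2=B$. Replacing $S$ by $\mathbb E[S|u]$, work in the Hilbert space of vector-valued functions of $u$.

Let $\theta_\lambda$ be the nearest point to $su$ in $\lambda\mathcal L$. It is an odd function of $u$, and $\|\theta_\lambda\|^2\le Bs$. The derivative of $\frac12\|su-\theta_\lambda\|^2$ with respect to $\log\lambda$ is

$$-\sup_{y\in\lambda\mathcal L}\mathbb E\langle y,su-\theta_\lambda\rangle,$$

and the total decrease of this function is at most $Bs/2$. So there is a $\lambda\in[e^{-B}/\beta,1/\beta]$ for which $\theta=\theta_\lambda$ satisfies

$$|\mathbb E\langle y,su-\theta\rangle|\le s\qquad(y\in\lambda\mathcal L).\tag{5}$$

Since $S\in\lambda\mathcal L$, Lemma 9 gives

$$s\,\mathbb E\langle S,u\rangle\le W(G,\theta)+s\le CR^{1/20}w(2).$$

It remains to show that $w(2)\le Cs(W(X,u)+1)$.

Let $N=\lfloor n\tau^2/4s\rfloor$. Let $u_1,\dots,u_N$ be independent copies of $u$, and put $\bar u=\sum u_k$ and $\bar\theta=\sum\theta(u_k)$. Couple the $u_k$ to $G$ one after another, each time optimally for $\theta$ against the current conditional law of $G$. This law has expected relative entropy at most $Ns$. By (ii), with probability at least $\frac12$ it is within distance $\sqrt n\,\tau$ of $\gamma$. Hence

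$$W(G,\bar\theta)\ge N(w(2)-s)/2.$$

Now take instead the coupling that maximises $\mathbb E\langle G,\bar\theta\rangle-I(G;u_1,\dots,u_N)$. It is exchangeable and has $\mathbb E\langle G,\bar\theta\rangle\ge W(G,\bar\theta)-Ns$.

Given the $u_k$, the vector $G$ has density proportional to $e^{\langle\bar\theta,g\rangle-\psi(g)}$ with respect to $\gamma$, where $\nabla\psi(G)=\mathbb E[\bar\theta|G]$. Integration by parts gives

$$\bar y:=\mathbb E[G|u_1,\dots,u_N]=\bar\theta-\mathbb E\big[\mathbb E[\bar\theta|G]\,\big|\,u_1,\dots,u_N\big].$$

Consequently $\mathbb E\cosh(\langle\bar y,v\rangle/2\lambda)\le(1+\varepsilon)^N\le1+2N\varepsilon$ for $|v|\le1$.

For a centred function $f$ of the $u_k$, interpolation between $p=2$ and $p=\infty$ gives $\sum_k\mathbb E|\mathbb E[f|u_k]|^p\le2^p\,\mathbb E|f|^p$. Summing over even $p$ shows that $y=\mathbb E[G|u_1]$ belongs to $8\lambda\mathcal L$. By (5),

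$$\mathbb E\langle G,\bar\theta\rangle=N\,\mathbb E\langle y,\theta(u_1)\rangle\le s\,\mathbb E\langle G,\bar u\rangle+8Ns.$$

Finally,

$$\mathbb E\langle G,\bar u\rangle\le N\,W(X,u)+\sqrt{2n\tau^3NB/s}\le N\big(W(X,u)+1\big),$$

which gives the required bound for $w(2)$. □

## §3. The proof of Proposition 3.

Proposition 6 concerns vectors whose entropy is a fixed proportion of $n$, while the entropy of $a$ is at most $2\log n$. To pass from one to the other, $a$ is repeatedly replaced by a sum of independent copies, which is then cut into pieces by chaining. The losses at the successive stages will be summable.

Two known results are needed. The first is the case of one summand in [Br, Corollary 1.3]. It rests on the recent solution of the Kannan–Lovász–Simonovits conjecture (see [B-K-L]). The second is Talagrand's majorising measure theorem, [T].

**Lemma 10.** If $X$ is isotropic and log-concave in $\mathbb R^n$, and $f$ is convex and $r$-Lipschitz, then

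$$\mathbb Ef(\alpha G)\le\mathbb Ef(X)+Cr\alpha^2\sqrt n\,e^{-c/\alpha^2}\qquad(0<\alpha\le c).\quad\square$$

**Lemma 11.** A finite set $A$ has successively finer partitions $\mathcal A_i$, with at most $2^{2^i}$ cells, such that for every $u\in A$

$$\sum_i2^{i/2}\operatorname{diam}A_i(u)\le C\,\mathbb E\max_{x\in A}\langle G,x\rangle.$$

Here $A_i(u)$ is the cell containing $u$. □

Let $K$ and $a$ be as in Proposition 3, and keep the notation $\tau=e^{-q}$. The integer $R$ will be fixed at the end. Constants depending on $R$ are written $C'$. The number $q$ is large in terms of $R$, and $n$ is large in terms of $q$.

**Lemma 12.** There is a subspace $F_1$ of codimension at most $n\tau$ with $K\supset\sqrt q\,(B_2\cap F_1)$ and with the following properties. Let $X$ be the Gaussian vector $G$ of $F_1$ conditioned on $K$. Then $\|G-X\|^2\le2n\tau^3$ for some coupling. Moreover, for every $r$-Lipschitz seminorm $f$, every $y\ge1$ and every integer $k\ge1$,

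$$\mathbb Ef(G)\le C\sqrt y\,\big(\mathbb Ef(X)+r\sqrt n\,e^{-y}\big),\tag{6}$$

$$\mathbb Ef(G)\le C2^k\big(\mathbb Ef(X)+r\sqrt n\,(C\tau)^{k/2}\big).\tag{7}$$

**Proof.** Let $F_1$ minimise $\kappa(K\cap F_1)+\tau^2\operatorname{codim}F_1$. The codimension bound is immediate, and the coupling comes from (ii).

Compare $F_1$ with its hyperplanes. This shows that each one-dimensional marginal of $X$ has density at most $e^{\tau^2}$ times the Gaussian density. The inclusion follows, and so does $(1-C\tau)\mathrm{Id}\le\operatorname{Cov}X\le\mathrm{Id}$. Lemma 10 now gives (6).

By (ii), write $X=G-e(G)$ with $0\le e'\le\mathrm{Id}$. Poincaré's inequality gives $\mathbb E\,e'(G)^2\le\mathbb E\,e'(G)\le C\tau\,\mathrm{Id}$.

For a matrix $0\le\Sigma\le\mathrm{Id}$, realise $G$ as $\Sigma^{1/2}g+(\mathrm{Id}-\Sigma)^{1/2}g'$. Then $\Sigma^{1/2}g=\mathbb E[X|g]+\mathbb E[e(G)|g]$. Applying (iii) to the last term gives

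$$\mathbb Ef(\Sigma^{1/2}g)\le\mathbb Ef(X)+\tfrac\pi2\,\mathbb Ef(\widetilde\Sigma^{1/2}g),$$

where $\widetilde\Sigma\le\mathrm{Id}$ is random, is independent of $g$, and has $\mathbb E\operatorname{tr}\widetilde\Sigma\le C\tau\operatorname{tr}\Sigma$. Starting from $\Sigma=\mathrm{Id}$ and iterating $k$ times gives (7). □

From now on everything takes place in $F_1$. Weight the law of $a$ by $h_K(a)$ and normalise the vectors. It may thus be assumed that $h_K(a)=1$, and so $|a|\le1$.

For a finite symmetric family $A$, write $f_A(x)=\max_{u\in A}\langle x,u\rangle$. Call $A$ *valid* if $\mathbb E(f_A(X)-1)_+\le1/n$.

Call $A$ *$b$-graded* if it is valid and is a disjoint union of at most $e^b$ symmetric classes $A_i$, with numbers $H_i\ge1$ such that

$$\log(\#A_i+1)\le H_i,\qquad|u|^2\le e^b/H_i\quad(u\in A_i).$$

The range of $a$ is $b$-graded, with a single class, for $H_1=3\log n$ and $b=\max(q,\log H_1)$.

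**Lemma 13.** Let $A\subset rB_2$ be a finite symmetric family with $\log\#A\le H$, where $H\ge r^{-2}$. Suppose that $\mathbb Ef_A(X)\le1+\eta$ and $\mathbb Ef_A(G)\le w$, where $w\ge1$. Let $\ell$ be a positive integer with $\ell r\le n^{-1/3}$. Then

$$A\subset(1+\eta+Cw/\ell)\operatorname{conv}A^*,$$

where $A^*$ is valid and has at most $C(\ell+\log(Hr^2))$ symmetric classes $A_i$, with

$$\log(\#A_i+1)\le H_i,\qquad|u|^2\le2^{\ell+1}/H_i\ \ (u\in A_i),\qquad(\ell r)^{-2}\le H_i\le2^{\ell+2}H.$$

**Proof.** Define $i_0$ by $2^{i_0}\le(\ell r)^{-2}<2^{i_0+1}$, and let $i_1$ be least with $2^{i_1}\ge2H$. Take the partitions of Lemma 11, with singleton cells for $i\ge i_1$.

For $i\ge i_0$, choose a point $\pi_i$ in each cell and put $\epsilon_i=3\cdot2^{i/2}\operatorname{diam}A_i(u)$. For $i<i_0$, use the single cell $A$, with $\pi_i=0$ and $\epsilon_i=3\cdot2^{i_0/2}r$. In both cases let

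$$v_i=\mathbb E\max_{x\in A_i(u)}\langle X,x-\pi_i\rangle.$$

Since $X$ is centred, $v_i$ decreases with $i$.

By concentration, outside an event of probability $Ce^{-2^{i_0}}$, each of these maxima is within $\epsilon_i$ of its mean, simultaneously for all cells. Comparing a cell with a subcell then gives

$$\langle X,\pi_{i+\ell}-\pi_i\rangle\le\lambda_i:=v_i-v_{i+\ell}+\epsilon_i+\epsilon_{i+\ell}.$$

For $i_0-\ell\le i<i_1$, let the $i$-th class consist of the vectors $\pm(\pi_{i+\ell}-\pi_i)/\lambda_i$ with $\lambda_i\neq0$, omitting repetitions. Put $H_i=2^{i+\ell+1}$. These vectors have length at most $\min(1,2^{-i/2})$. Their union is valid because $X$ is symmetric and $2^{i_0}\ge\sqrt n$. Lastly,

$$u=\frac1\ell\sum_i(\pi_{i+\ell}-\pi_i),\qquad\frac1\ell\sum_i\lambda_i\le1+\eta+Cw/\ell.\quad\square$$

**Sums of independent copies.** Let $a$ be any symmetric random vector in a $b$-graded family, with $b$ large. Let $\sigma'\ge e^{21b}\max H_i$. Put $N_i=\lfloor\sigma'/H_i\rfloor$ and $N=\sum N_i$.

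For $k\le N$, take independent copies $a_k$ of $a$ and independent indices $i_k$, equal to $i$ with probability $N_i/N$. Put

$$\alpha_k=N_{i_k}^{-1}a_k\mathbf 1_{\{a_k\in A_{i_k}\}},\qquad V=\sum_k\alpha_k,\qquad Z=\sum_kN_{i_k}^{-1}\mathbf 1_{\{a_k\in A_{i_k}\}}.$$

The variable $Z$ has mean $1$ and variance at most $e^{-20b}$. Also $\sum|\alpha_k|^2\le2e^bZ/\sigma'$, so that $\mathbb E|V|^4\le Ce^{2b}/\sigma'^2$.

Let $U=V$ if $Z\le1+e^{-b}$ and $|V|^2\le e^{8b}/\sigma'$, and let $U=0$ otherwise. By Hölder's inequality,

$$\|V-U\|\le Ce^{-3b}/\sqrt{\sigma'}.\tag{8}$$

Each class contributes at most $2N_i$ terms to $U$. So the range of $U$ satisfies the hypotheses of Lemma 13 with

$$H=2e^b\sigma',\qquad r^2=e^{8b}/\sigma',\qquad\eta=2e^{-b}+2/n.$$

**The quantity to be estimated.** Put $\sigma=n\tau^R$ and $d=n\tau^{1/10}$. Fix the following, in this order:

$$\ell_0=\lceil C2^R\rceil,\qquad B=2^{\ell_0+1},\qquad\beta'=e^B\sqrt{Rq},\qquad C_1=2R\lceil e^{2B}+1\rceil,$$

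$$h=\frac q{40(C_1+1)\beta'},\qquad M=\lceil n\tau^{-2C_1}\rceil,\qquad\Gamma=M/d.$$

Thus $h=\sqrt q/C'$.

Given $M$ unit vectors $t$, let $F_0$ be spanned by the eigenvectors of $\sum t\otimes t$ with eigenvalue at most $\Gamma$. Its codimension is at most $d$. Put

$$P=\{x\in F_0:|\langle x,t\rangle|\le h\text{ for all }t\}.$$

For a centred law $\mu$, let $W_P(\mu,a)$ be the maximum of $\mathbb E\langle Y,a\rangle$ over couplings with $Y\sim\mu$ and $\mathbb E[Y|a]\in P$. By the minimax theorem and Kantorovich duality,

$$W_P(\mu,a)=\inf\Big\{\int f\,d\mu+\mathbb Ef^*(a')+\mathbb Eh_P(a-a')\Big\}.\tag{9}$$

Here $a'$ is a function of $a$, and $f$ is a maximum of finitely many affine functions. The same applies to any symmetric set in place of $P$. Define

$$\omega(a,P)=\inf\big\{W_{P\cap F}(\mu,a)+D(\mu)/\sigma+\operatorname{codim}F/d\big\},$$

the infimum being over centred laws $\mu$ and subspaces $F$.

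For fixed $f$, the centred law minimising $\int f\,d\mu+D(\mu)/\sigma$ has density proportional to $e^{-\sigma f+\text{linear}}$ with respect to $\gamma$. So it is enough to consider strongly log-concave $\mu$.

The following way of coupling $V$ with a centred, strongly log-concave $Y\sim\mu$ will be used twice.

Suppose that the pairs $(i_j,\alpha_j)$, $j<k$, have been coupled to $Y$. Let $\mu_k$ be the conditional law of $Y$, let $S_{k-1}$ be its mean, and let $\bar\mu_k$ be its centred translate. Choose a subspace $F_k$, and couple $a_k$ so as to attain $W_{P\cap F_k}(\bar\mu_k,a)$. Draw $i_k$ independently and retain only $(i_k,\alpha_k)$.

These pairs have the required joint law, and $(S_k)$ is a martingale with $S_k-S_{k-1}\in P\cap F_k$. Since $D(\bar\mu_k)\le D(\mu_k)$,

$$\mathbb E\big[\langle S_k-S_{k-1},\alpha_k\rangle\,\big|\,\text{past}\big]\ge\frac1N\Big(\omega(a,P)-\frac{D(\mu_k)}\sigma-\frac{\operatorname{codim}F_k}d\Big).\tag{10}$$

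Each step reveals information at most $\sum_iN_iH_i/N$ about $Y$. Hence, using (ii),

$$\mathbb ED(\mu_k)\le D(\mu)+e^b\sigma',\qquad\|S_k\|^2\le2e^b\sigma'.\tag{11}$$

By (8) and (11), replacing $V$ by $U$ changes its correlation with any $S_k$ by at most $e^{-b}$. The same construction applies to multiples of $P$.

**Lemma 14.** If $\sigma'=\sigma e^{-4b}/\Gamma$ and $\lambda\ge1$, then

$$\omega(a,\lambda P)\le\omega\big(U,(1+e^{-b})\lambda P\big)+3e^{-b}.$$

**Proof.** Take $\mu$ and $F$ nearly optimal for the right side, with $\mu$ strongly log-concave. In the construction above, let $F_k$ consist of the vectors of $F$ orthogonal to every $t$ with $|\langle S_{k-1},t\rangle|>e^{-b}h$.

Once one of these coordinates exceeds $e^{-b}h$, it never moves again. So $S_N\in(1+e^{-b})\lambda P\cap F$, and the same is true of $\mathbb E[Y|U]$.

Since $S_{k-1}\in F_0$, the expected number of such $t$ is at most $\Gamma e^{2b}\|S_{k-1}\|^2\le e^{-b}d$. Now sum (10) and use (11). □

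As long as $b\ge q^{4/5}$, apply Lemma 14 and then Lemma 13, with $\ell=\lceil(b+q)^{3/4}\rceil$. Here $nr^2\le e^{C'(b+q)}$, so (6) allows $w=C'\sqrt{b+q}$. The family $A^*$ is $\ell$-graded. Since $\ell\le b/9$, its numbers $H_i$ are small enough for the next round.

Writing each value of $U$ as a convex combination gives a symmetric random vector $a^*\in A^*$ with

$$\mathbb E[a^*|U]=U/\lambda,\qquad1\le\lambda\le1+C'(b+q)^{-1/4}.$$

Any coupling with $U$ extends to one with $a^*$. So $\omega(U,\cdot)\le\lambda\,\omega(a^*,\cdot)$.

The sum of all the errors tends to $0$ as $q\to\infty$, uniformly in $n$. The process ends with a vector $\hat a$ in a $b$-graded family, where $q^{3/4}\le b<q^{4/5}$, and

$$\omega(a,P)\le2\,\omega(\hat a,2P)+1.\tag{12}$$

The law of $\hat a$ does not depend on the choice of the vectors $t$.

**Lemma 15.** The vectors $t$ can be chosen so that $\omega(\hat a,2P)\le CR^{1/20}$.

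**Proof.** Suppose that $\omega(\hat a,2P)\ge\Lambda_1$ for every choice, where $\Lambda_1\ge1$. Form $U$ from $\hat a$ with $\sigma'=\sigma e^{-b}$. The aim is to construct a vector $S$ to which Proposition 6 applies.

*Small covariance.* Fix the vectors $t$ and use the coupling construction with $\mu=\gamma$ and $2P$. Each subspace $F_k$ of codimension at most $d$ produces a conditional covariance matrix $\Delta$ for $S_k-S_{k-1}$.

Given $Q\ge0$ of trace $1$, take $F_k$ orthogonal to the eigenvectors of $Q$ with eigenvalue above $1/d$. Then $\operatorname{tr}Q\Delta\le\operatorname{tr}\Delta/d$. By the minimax theorem, there is a random choice of $F_k$ for which the averaged covariance $\Delta_k$ is at most $(\operatorname{tr}\Delta_k+\sigma/N)d^{-1}\mathrm{Id}$. Include this random choice in the history.

By (11), $\mathbb E\sum\operatorname{tr}\Delta_k\le2\sigma$. Stop the martingale just before this sum would exceed $4\sigma$, and call the result $S$. With probability at least $\frac12$ it is never stopped. So (10) gives

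$$\mathbb E\langle S,U\rangle\ge\Lambda_1/2-2,\qquad\mathbb E\,S\otimes S\le5\tau^{R-1/10}\,\mathrm{Id}.\tag{13}$$

The martingale $\langle S_k,t\rangle$ has increments at most $2h$. Up to the stopping time, its predictable variance is at most $5\tau^{R-1/10}$. Freedman's inequality gives $\mathbb P(|\langle S,t\rangle|\ge2hj)\le2\tau^{2j}$ for $j\ge1$. So, with $h'=2(C_1+1)h$,

$$\mathbb E\big(|\langle S,t\rangle|-h'\big)_+\le\tau^{C_1}\quad\text{for each chosen }t.\tag{14}$$

Both (13) and (14) survive when $S$ is replaced by $\mathbb E[S|U]$.

*All directions.* The functions $S=\mathbb E[G|U]$ that arise from couplings and satisfy (13) form a compact convex set $\mathcal S$. It does not depend on the vectors $t$.

Let $\nu$ be any probability measure on the sphere, and sample the $M$ vectors $t$ from $\nu$. Symmetrisation and the contraction principle show that, for some sample, the empirical mean and the $\nu$-mean of $(|\langle y,\cdot\rangle|-h')_+$ differ by at most $8\sqrt{n/M}$ for all $|y|\le2\sqrt n$. Every $S\in\mathcal S$ has $\mathbb P(|S|>2\sqrt n)\le e^{-n/2}$. So (14) provides an $S\in\mathcal S$ with

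$$\int\mathbb E\big(|\langle S,v\rangle|-h'\big)_+\,d\nu(v)\le10\,\tau^{C_1}.$$

By the minimax theorem, a single $S\in\mathcal S$ satisfies this for every $\nu$. In particular $\mathbb P(|\langle S,v\rangle|>2h')\le10\tau^{C_1}$ for every unit vector $v$.

Now $2\beta'h'=q/10$ and $\mathbb E e^{2\beta'|\langle S,v\rangle|}\le2e^{2\beta'^2}$. Splitting the expectation at $2h'$ gives

$$\mathbb E\cosh\beta'\langle S,v\rangle-1\le5\beta'^2\tau^{R-1/5}+\big(20e^{2\beta'^2}\tau^{C_1}\big)^{1/2}\le\tau^{R-1/4}.$$

That is, $\beta'S\in\mathcal L$.

*Conclusion.* For the range of $U$ one has $nr^2\le\tau^{-R-1}$. So (7), with $k=R+2$, allows $w\le\ell_0$. Lemma 13, with $\ell=\ell_0$, gives a symmetric $u\in A^*$ with $\mathbb E[u|U]=U/C$. There are at most $q$ classes.

Put $u_i=u\mathbf 1_{\{u\in A_i\}}$, $\ p_i=\mathbb P(u\in A_i)$ and $s_i=(p_i+q^{-2})H_i$. Then $s_i$ lies in the range required in Section 2, and

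$$\mathrm{Ent}(u_i)\le s_i,\qquad W(X,u_i)\le p_i+1/n,\qquad\sqrt{s_i/B}\,\|u_i\|\le p_i+q^{-2}.$$

Apply Proposition 6 to each $u_i$ and add. This gives $\mathbb E\langle S,U\rangle\le CR^{1/20}$, and (13) bounds $\Lambda_1$ as required. □

**Proof of Proposition 3.** By (12), Lemma 15 and (9), there are a centred $\mu$, a subspace $F$, and $f$ and $a'$ with

$$\int f\,d\mu+\mathbb Ef^*(a')+\mathbb Eh_{P\cap F}(a-a')+\frac{D(\mu)}\sigma+\frac{\operatorname{codim}F}d\le\Lambda_2:=CR^{1/20}.$$

Subtract from $f$ a supporting affine function at $0$. This translates $a$ and $a'$ by a fixed vector $\zeta$ and leaves the sum unchanged. Afterwards $f\ge0=f(0)$, so every term is non-negative.

The next step follows the symmetrisation argument of [M-P]. By Prékopa's theorem, the function

$$\phi(z)=-\log\mathbb E\exp\Big(-\sigma f(z+G/\sqrt2)-\sigma f(z-G/\sqrt2)\Big)$$

is convex. Let $Y,Y'$ be independent with law $\mu$. Apply the Gibbs variational principle to the law of $(Y-Y')/2$ given $(Y+Y')/2$. Together with Jensen's inequality and the chain rule for entropy, this gives

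$$\phi(0)\le\mathbb E\,\phi\Big(\frac{Y+Y'}2\Big)\le2\sigma\int f\,d\mu+2D(\mu)\le2\Lambda_2\sigma.$$

Hence the symmetric set

$$K'=\sqrt2\,\{x:f(x)+f(-x)\le2\Lambda_2+1\}$$

has cost at most $2\Lambda_2\sigma+1\le n\tau^{R-1}$. Also $h_{K'}\le\sqrt2\,(2\Lambda_2+1+f^*)$. Since $a$ is symmetric,

$$\mathbb Eh_{K'\cap P\cap F}(a)\le\mathbb Eh_{K'\cap P\cap F}(a-\zeta)\le C\Lambda_2.$$

Restrict $K'$ to $F\cap F_0$. The total codimension of this subspace is at most $n\tau+(\Lambda_2+1)d\le n\tau^{1/20}$. Let $\mathcal T$ consist of the projections onto it of the vectors $t/h$.

The proposition holds with $\Lambda=CR^{1/20}$ and $\Theta=(R-1)/3$. Finally, fix $R$ so large that $(2\Lambda)^5\le\Theta$. □

## Appendix.

The best constant in Theorem 2 is not determined here. It may be that cubes are exactly extremal, so that

$$|K\otimes L|\ge2^{-nm}|K|^m|L|^n.$$

If $L=B_2^m$ and $m\to\infty$, this inequality becomes the statement from [B] that the cube has the largest volume ratio among symmetric bodies. The question in the appendix to [B] has recently been settled for symmetric bodies, again in favour of the cube, by Li and Huang [L-H]. The methods above lose large constants and give no information about the exact inequality.
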